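\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\M{\mathcal M}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\K{\mathcal K}
\def\cP{\mathcal P}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ve{\varepsilon}
\def\ka{\kappa}
\def\la{\lambda}
\def\si{\sigma}
\def\om{\omega}
\def\pa{\partial}
\def\pg{p_{\rm geom}}
\def\ev{{\rm ev}}
\def\osc{{\rm osc}}
\def\dist{{\rm dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}

\begin{document}

\title[Maximal functions associated to hypersurfaces]{Maximal functions associated to hypersurfaces in $\RR^3$ with height $h<2$: the critical exponent, and a counterexample in higher dimensions}
\author{Claude}
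\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical Lebesgue exponent of the maximal averaging operator associated to any smooth, transversal surface of finite type in $\RR^3$ with height $h<2$. The exponent was not known for an exceptional class of surfaces with singularities of type $A$, nor for general non-analytic surfaces of type $A$. Our result proves a conjecture of Buschenhenke, Ikromov and M\"uller on the effective multiplicity. It also proves, in dimension three, their geometric conjecture that the critical exponent can be found by testing on convex bodies. We then show that the geometric conjecture is false in every dimension $d\ge 21$, even for convex analytic hypersurfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Given a smooth hypersurface $S\subset\RR^d$ with surface measure $d\si$ and a density $0\le\rho\in C_0^\infty(S)$, put
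$$
A_tf(x):=\int_S f(x-ty)\rho(y)\,d\si(y),\qquad \M f(x):=\sup_{t>0}|A_tf(x)|.
$$
For the sphere, $\M$ is bounded on $L^p(\RR^d)$ exactly when $p>d/(d-1)$, by the theorems of Stein \cite{St76} and Bourgain \cite{Bo}. For $d\ge3$, Greenleaf \cite{Gr} obtained the same range under non-vanishing of the Gaussian curvature. We are interested in degenerate points, under the usual hypothesis.

\begin{assumption}[Transversality]\label{trans}
No affine tangent hyperplane of $S$ contains the origin.
\end{assumption}

Fix $x^0\in S$. In suitable linear coordinates, $x^0=(0,\dots,0,1)$ and $S$ is locally the graph of $1+\phi$ over a small ball $\Omega\subset\RR^{d-1}$ about the origin, where $\phi(0)=0$ and $\nabla\phi(0)=0$. We write $\mu:=\rho\,d\si$, and $\mu_t$ for its dilates, so that $A_tf=f*\mu_t$. The {\it critical exponent} $p_c(x^0)$ is the infimum of all $p$ for which $\M$ is $L^p$-bounded whenever $\rho$ is supported sufficiently close to $x^0$.

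Let $d=3$, let $S$ be of finite type, and let $h=h(x^0,S)$ be Varchenko's height of $\phi$, that is, the supremum of its Newton distances over all local coordinate systems. Ikromov, Kempe and M\"uller \cite{IKM} proved that $p_c(x^0)=h$ if $h\ge2$. Buschenhenke, Dendrinos, Ikromov and M\"uller \cite[Theorems 1.2 and 1.3]{BDIM} proved the same formula if $h<2$ and both principal curvatures vanish at $x^0$.

There remains the case where $h<2$ and exactly one principal curvature vanishes. By \cite[Theorem 3.1]{BDIM} we may then assume that
\begin{equation}\label{normal}
\phi(x)=b(x)(x_2-\psi(x_1))^2+b_0(x_1),
\end{equation}
where $b(0)\neq0$, $\psi(x_1)=O(x_1^2)$, and $b_0$ vanishes to finite order $n\ge3$. This is a singularity of type $A_{n-1}$, and $h=2n/(n+2)$. Here the height does not determine $p_c$. Call a number $\ga\in(0,n/2)$ {\it admissible} if there is a smooth function $a$ with $a(0)=0$ such that, near the origin,
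\begin{equation}\label{adm}
|\pa_1\phi(x)|\lesssim\big(|x_1-a(x_2)|+|x_2|^{1/\ga}\big)^{n-1}.
\end{equation}
We define the {\it effective multiplicity} by
\begin{equation}\label{ne}
n_e:=\sup\big(\{n/2\}\cup\{n-\ga:\ \ga\text{ admissible}\}\big).
\end{equation}
This notion is due to Buschenhenke, Ikromov and M\"uller \cite{BIM}, whose definition we compare with \eqref{ne} in Section \ref{effective}. They conjectured that $p_c(x^0)=\max\{3/2,2n_e/(n_e+1)\}$ (see \cite[Conjecture 1]{BIM}), and proved this for analytic $\phi$ outside an exceptional class $\A^e$. One prototypical family in $\A^e$ was later treated in \cite{FIO} by means of FIO-cone multipliers, and these estimates were applied to mixed homogeneous surfaces in \cite{BLMW}. The conjecture has remained open for the class $\A^e$ in general, and for non-analytic surfaces.

A second conjecture in \cite{BIM} concerns every dimension. For $E\subset\RR^d$, let $|E\cap S|$ denote the measure of $\{x\in\Omega:(x,1+\phi(x))\in E\}$. Let $\pg(x^0)$ be the infimum of all $p\ge1$ such that, for some small ball $\Omega$,
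\begin{equation}\label{geom}
\int_\Omega\big|\big((z',z_d(z'))+T\big)\cap S\big|^p\,dz'\le C|T|
\end{equation}
for all symmetric convex bodies $T\subset\RR^d$ and all $C^1$-functions $z_d$ with $z_d(0)=1$, $\nabla z_d(0)=0$ and $|\nabla z_d|\le1/6$. It is shown in \cite[Section 1.3]{BIM} that \eqref{geom} holds if $\rho(x^0)>0$ and $\M$ is $L^p$-bounded. Hence
\begin{equation}\label{easy}
\pg(x^0)\le p_c(x^0).
\end{equation}
The {\it geometric conjecture} asserts that equality holds.

Our main theorem removes the curvature hypothesis from the main theorem of \cite{BDIM}, and does not require analyticity.

\begin{thm}\label{main}
Let $S\subset\RR^3$ be a smooth hypersurface of finite type which satisfies Assumption \ref{trans}, and let $h=h(x^0,S)<2$. Then $p_c(x^0)=\pg(x^0)=p_0$, where
$$
p_0:=\begin{cases}\max\Big\{\dfrac32,\dfrac{2n_e}{n_e+1}\Big\}&\text{if exactly one principal curvature vanishes at }x^0,\\[3mm]
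\max\{3/2,h\}&\text{otherwise.}\end{cases}
$$
More precisely, there is a neighborhood $U$ of $x^0$ such that for $0\le\rho\in C_0^\infty(U)$ the operator $\M$ is bounded on $L^p(\RR^3)$ for all $p>p_0$. If $\rho(x^0)>0$, it is unbounded for $p<p_0$.
\end{thm}

For example, $\phi=x_2^2+x_1x_2^k+x_1^n$, with $k\ge2$ and $n\ge4$, belongs to $\A^e$, and the theorem applies with $n_e=n-(n-1)/k$. Together with \cite{IKM}, the theorem settles the geometric conjecture in dimension three.

\begin{cor}\label{cor}
For every smooth hypersurface $S\subset\RR^3$ of finite type which satisfies Assumption \ref{trans}, and every $x^0\in S$, we have $p_c(x^0)=\pg(x^0)$.
\end{cor}

In high dimensions the conjecture fails.

\begin{thm}\label{counter}
For every $d\ge21$ there is a convex, real analytic function $\phi$ near $0\in\RR^{d-1}$, with $\phi(0)=0$, $\nabla\phi(0)=0$ and Hessian of rank $8$ at the origin, such that the graph of $1+\phi$ satisfies
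$$
\pg(x^0)\le\frac{21}{20}<\frac{62}{59}\le p_c(x^0).
$$
\end{thm}

We do not address the endpoint $p=p_c(x^0)$, nor the geometric conjecture for $4\le d\le20$.

\medskip
As in \cite{BDIM,BIM}, the proof of Theorem \ref{main} begins with stationary phase in $x_2$. At frequency $\la$ we then replace the phase by polynomials on squares of side $\la^{-\ve}$. We decompose according to the distance to the roots of their second derivatives, in the manner of Phong and Stein \cite{PhS}. Each piece is a multiplier which lives near a cone, and we bound it by the wave envelope estimate of Guth, Wang and Zhang \cite{GWZ}. The idea of using that estimate in this problem comes from \cite{FIO}. We use it through a criterion which only requires counting the envelopes that cover the convolution kernel (Proposition \ref{cone}). The effective multiplicity enters through a single sublevel set estimate (Proposition \ref{sublevel}), which is stable under smooth perturbations.

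We write $\|m\|_{M_p}$ for the norm of the Fourier multiplier operator $m(D)$ on $L^p$. In the presence of a large parameter $\la$ and a small $\ve>0$, the notation $A\lessapprox B$ means $A\le C_\ve\la^{C\ve}B$ with $C$ independent of $\ve$. A quantity is {\it negligible} if it is $O(\la^{-K})$ for every $K$.

\section{The effective multiplicity, and necessary conditions}\label{effective}

Let $\phi$ be given by \eqref{normal}. In \cite{BIM}, $\phi$ is said to be of type $\A^+$ if $\psi$ vanishes to order $m>n/2$, and of type $\A^-$ otherwise.

For type $\A^+$, the effective multiplicity is defined there as follows. Let $\tilde\phi$ represent $\phi$ in local coordinates $y$ with $x=(\varphi(y),y_2)$. Let $\ga_y\ge0$ be minimal such that the Taylor support of $\tilde\phi(y)-\tilde\phi(0,y_2)$ lies in $\{t_1+\ga_yt_2\ge n\}$. The effective multiplicity is $\sup_y(n-\ga_y)$, and it exceeds $n/2$. Now, with $a:=\varphi(0,\cdot)$, we have $|y_1|\sim|x_1-a(x_2)|$ and $|\pa_1\tilde\phi|\sim|\pa_1\phi|$. By Taylor's formula, \eqref{adm} holds for this $a$ if and only if $\ga\ge\ga_y$. So the two definitions agree.

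For type $\A^-$, the Taylor support of $\phi$ contains $(m,1)$, where $m\le n/2$. If some $\ga$ were admissible, we could increase it to lie in $[1,n/2)$ and then take $a=0$. This would give $m+\ga\ge n$, which is impossible. Thus $n_e=n/2$ and $2n_e/(n_e+1)=h$, in accordance with the result of \cite{BIM} for this type.

\subsection{The partial Legendre transform}
Let $X(u,s)$ be the solution of $\pa_2\phi(u,X)=-s$ near the origin, and put
$$
F(u,s):=\phi(u,X(u,s))+sX(u,s).
$$
Then $F_s=X$, $F_u=\pa_1\phi(u,X)$ and $F(u,0)=b_0(u)$. At the origin, $F_{ss}\ne0$, while $F_u,F_s,F_{uu},F_{us}$ vanish. Let $\al(s)$ be the solution of $\pa_u^{n-1}F(\al(s),s)=0$ with $\al(0)=0$. Then
\begin{equation}\label{taylor}
F(\al(s)+y,s)=B_0(s)+\sum_{j=1}^{n-2}B_j(s)y^j+y^nB_n(y,s),\qquad B_n(0,0)\ne0 .
\end{equation}
Let $k_j\in[1,\infty]$ be the order of vanishing of $B_j$ at $0$. Note that $k_0=2$ and $k_1\ge2$. We put
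$$
\ga_0:=\max_{1\le j\le n-2}\frac{n-j}{k_j},\qquad N:=\max\{3,n_e\},
$$
so that $p_0=2N/(N+1)$.

\begin{lemma}\label{legendre}
We have $N\ge\max\{3,\,n/2,\,n-\ga_0\}$.
\end{lemma}

\begin{proof}
It suffices to show that every $\ga\in(\ga_0,n/2)$ is admissible. Write $x=(u,X(u,s))$, $y:=u-\al(s)$ and $\varrho:=|y|+|s|^{1/\ga}$. By \eqref{taylor},
$$
|\pa_1\phi(x)|=|F_u|\lesssim\varrho^{n-1},\qquad x_2=F_s=B_0'(s)+O(\varrho^{\,l}),
$$
where $l:=\min\{n-\ga,n-1\}>\max\{1,\ga\}$. Let $s':=(B_0')^{-1}(x_2)$ and $a(x_2):=\al(s')$. Then $|s-s'|\lesssim\varrho^{\,l}$, and hence
$$
\varrho\lesssim|x_1-a(x_2)|+|x_2|^{1/\ga}+\varrho^{\,l}+\varrho^{\,l/\ga}.
$$
Near the origin the last two terms can be absorbed, and \eqref{adm} follows.
\end{proof}

\subsection{Necessary conditions}
The following examples are those of \cite{IKM,BIM}. We record them in our notation.

\begin{prop}\label{nec}
For $d=3$ we have $\pg(x^0)\ge\max\{3/2,h\}$. If $\phi$ is of the form \eqref{normal}, then also $\pg(x^0)\ge2n_e/(n_e+1)$.
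\end{prop}

\begin{proof}
Assume \eqref{geom}. Balls of radius $\de\to0$, with $z_3=1+\phi$, give $\de^{2p}\lesssim\de^3$, so $p\ge3/2$.

Let $h'<h$. There are local coordinates $y$ and weights $\ka_1,\ka_2>0$ with $\ka_1+\ka_2\le1/h'$ such that the Taylor support of $\phi$ in these coordinates lies in $\{\ka\cdot t\ge1\}$. Then $|\phi|\lesssim\de$ where $|y_i|\le\de^{\ka_i}$. The choice $T=[-2,2]^2\times[-C\de,C\de]$, $z_3=1$ gives $p\ge h'$.

It remains to show that $p\ge2(n-\ga)/(n-\ga+1)$ for admissible $\ga$. Put $\phi_0(x_2):=\phi(a(x_2),x_2)$, let $z_3=1+\phi_0(z_2)$ for $z_2$ near $0$, and for small $r$ let
$$
T:=[-2,2]\times[-r^{n-\ga},r^{n-\ga}]\times[-Cr^n,Cr^n].
$$
Suppose that $|z_2|\le r^\ga$, $|x_2-z_2|\le r^{n-\ga}$ and $|x_1-a(x_2)|\le r$. Then $|x_2|\le2r^\ga$, so \eqref{adm} and $\phi_0'(0)=0$ give $|\phi(x)-\phi_0(z_2)|\lesssim r^n$. Thus \eqref{geom} implies $r^\ga r^{(n-\ga+1)p}\lesssim r^{2n-\ga}$, which is the claim.
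\end{proof}

\section{Auxiliary estimates}\label{aux}

\subsection{A sublevel set estimate}
We shall use repeatedly that $|\{|f|\le\be\}|\le C_k\be^{1/k}$ on any interval where $|f^{(k)}|\ge1$.

\begin{prop}\label{sublevel}
There is an open interval $V\ni0$ with the following property. Let $\ell$ be an affine function, $J\subset V$ an interval, and $r,\be>0$. If
$$
|\{u\in V:\ |F_u(u,s)-\ell(s)|\le\be\}|\ge r\qquad\text{for every }s\in J,
$$
then $|J|\,r^{N-1}\le C\be$, where $C$ depends only on $F$.
\end{prop}

\begin{proof}
Put $\nu:=n-1$ and $q:=N-1\ge\max\{2,\nu-\ga_0\}$. If $V$ is small, then $r\le1$ and $r^\nu\lesssim\be$. This settles the case $\ga_0=0$, so let $\ga_0>0$. After replacing $J$ by a quarter of it, we have $R^{\ga_0}/2\le|s|\le R^{\ga_0}$ on $J$, with $R$ small. If $r\ge R$, then $|J|r^q\le r^{\ga_0+q}\le r^\nu\lesssim\be$. Assume therefore that $r<R$, and put
$$
G_R(v,w):=R^{-\nu}F_u\big(\al(R^{\ga_0}w)+Rv,\ R^{\ga_0}w\big),
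$$
$$
J':=R^{-\ga_0}J,\qquad\si:=|J'|,\qquad r':=r/R,\qquad\be':=R^{-\nu}\be .
$$
Since $q+\ga_0\ge\nu$, it suffices to prove
\begin{equation}\label{resc}
\si\,(r')^q\lesssim\be'.
\end{equation}
For this we may assume $\be'\ll r'\le1$.

By \eqref{taylor}, as $R\to0$ the function $G_R$ converges in $C^\infty_{\rm loc}$ to a polynomial
$$
G_0(v,w)=cv^\nu+\sum_{j=0}^{\nu-2}c_jv^jw^{(\nu-j)/\ga_0},\qquad c\ne0.
$$
Here $c_j\neq0$ if and only if $(\nu-j)/\ga_0=k_{j+1}$, which happens for at least one $j$. Formula \eqref{taylor} also gives a constant $C_0$ such that $|\pa_vG_R|\ge1$ on the part of the rescaled domain where $|v|\ge C_0$ and $|w|\le1$. Let $H$ be the difference of $G_R$ and the rescaled affine function, and let
$$
E:=\{(v,w):\ |v|\le C_0,\ w\in J',\ |H(v,w)|\le\be'\}.
$$
For every $w\in J'$, the section of $E$ at $w$ then has measure at least $r'/2$.

\medskip
{\bf Case 1: $c_j\ne0$ for some $j\ge1$.} Given a real point $(v_0,w_0)$ with $w_0\ne0$, let $k\ge1$ be minimal with $\pa_v^kG_0(v_0,w_0)\neq0$. We claim that $k\le q$.

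If $v_0=0$, then $c_k\neq0$, so $\nu-k\ge\ga_0$. If $v_0\ne0$, note that $k-1$ is the multiplicity of $v_0$ as a root of $\pa_vG_0(\cdot,w_0)$. This polynomial has degree $\nu-1$ and no term $v^{\nu-2}$, so $k\le\nu-1$. This suffices if $\ga_0\le1$. If $\ga_0>1$, write $\ga_0=A/B$ in lowest terms, so that $A\ge2$. Then $A$ divides $\nu-j$ whenever $c_j\ne0$. The roots are therefore invariant under multiplication by $A$-th roots of unity, and $A(k-1)\le\nu-1$. Either $k\le2$, or $A+k-1\le A(k-1)\le\nu-1$ and hence $k\le\nu-\ga_0$. The claim follows.

By compactness, for small $R$ the sections of $E$ have measure $O((\be')^{1/q})$. This gives \eqref{resc}.

\medskip
{\bf Case 2: $G_0=cv^\nu+c_0w^{k_1}$.} Since $k_1\ge2$, we have $\ga_0\le\nu/2$ and $q\ge\max\{2,\nu/2\}$. Moreover, $|\pa_v^\nu H|\sim1\sim|\pa_w^2H|$ on $[-C_0,C_0]\times J'$. Put $t_0:=(\be')^{1/2}$. If $\si\le t_0$, then \eqref{resc} follows from $(r')^q\le(r')^{\nu/2}\lesssim t_0$.

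Let $\si>t_0$. For $t=2^kt_0$ with $k\ge1$, let $E_t$ be the part of $E$ where $t/2<|\pa_wH|\le t$, and let $E_{t_0}$ be the part where $|\pa_wH|\le t_0$. For fixed $v$, the section of $E_t$ has measure $O(\be'/t)$. Fix $w_1\in J'$. If $(v,w)\in E_t$, then $|H(v,w_1)|\lesssim t\si+\si^2$, which confines $v$ to a set of measure $O((t\si+\si^2)^{1/\nu})$. Therefore
$$
r'\si\lesssim|E|\lesssim\sum_t\frac{\be'}t(t\si+\si^2)^{1/\nu}\lesssim t_0\,\si^{2/\nu}.
$$
It follows that $\si(r')^q\lesssim\si(t_0/\si)^q\si^{2q/\nu}\le\si(t_0/\si)^2\si=\be'$.
\end{proof}

\subsection{Multipliers supported near a cone}\label{cones}
Let $J$ be a compact interval and $\ka\ge0$, and let $g\in C^3(J)$ satisfy
\begin{equation}\label{curv}
|g''|\sim\ka,\qquad|g'''|\lesssim\ka/|J|.
\end{equation}
For $\la,\Delta>0$ consider the set
$$
\Gamma:=\{\xi\in\RR^3:\ \xi_3\sim\la,\ \ s:=\xi_2/\xi_3\in J,\ \ |\xi_1/\xi_3+g(s)|\le\Delta\},
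$$
a neighborhood of the cone generated by $\mathbf c(s):=(-g(s),s,1)$. Let $\si$ be the largest number of the form $2^{-k}|J|$, $k\ge0$, with $\ka\si^2\le\Delta$. We denote by $\tau$ the dyadic subintervals of $J$ of length at least $\si$, and by $\theta$ those of length $\si$. If $s_\tau$ is the center of $\tau$, we put
\begin{equation}\label{norm}
\|x\|_\tau:=\la\Delta|x_1|+\frac{\la\si^2}{|\tau|}|x\cdot\mathbf c'(s_\tau)|+\frac{\la\si^2}{|\tau|^2}|x\cdot\mathbf c(s_\tau)|.
\end{equation}
Since $\ka\si^2\le\Delta$, any point of $2\tau\cap J$ in place of $s_\tau$ gives an equivalent norm. The unit ball $U_\tau$ of this norm is the {\it wave envelope} of $\tau$. Let $W_\tau(x):=|U_\tau|^{-1}(1+\|x\|_\tau)^{-10}$ and $\Gamma_\theta:=\{\xi\in\Gamma:s\in2\theta\}$.

We use the following theorem \cite[Theorem 1.1]{GWZ}. Cover the $R^{-1}$-neighborhood of the truncated light cone in $\RR^3$ by boundedly overlapping sectors of angular width $R^{-1/2}$, and let $\hat f_j$ be supported in the $j$-th sector. Then
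\begin{equation}\label{gwz}
\Big\|\sum_jf_j\Big\|_4\le C_\ve R^\ve\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_4 .
\end{equation}
The next lemma is the wave envelope estimate \cite[Theorem 1.3]{GWZ} for the cone above. Extensions to general cones are known; see the appendix of \cite{MG}. Since we need uniformity in $g$, we derive it from \eqref{gwz}. The first step follows \cite[Lemma 1.4]{GWZ}, and the second uses the approximation idea of Pramanik and Seeger \cite{PrS}.

\begin{lemma}\label{envelope}
If $f_\theta\in L^2$ and $\hat f_\theta$ is supported in $\Gamma_\theta$, then
$$
\Big\|\sum_\theta f_\theta\Big\|_4^4\le C_\ve\Big(\frac{|J|}\si\Big)^\ve\sum_\tau\Big\|W_\tau*\sum_{\theta\subset\tau}|f_\theta|^2\Big\|_2^2 .
$$
The constant depends only on $\ve$ and the implicit constants above.
\end{lemma}

\begin{proof}
If $\si=|J|$, then $\Gamma$ lies in a fixed dilate of the polar body of $U_J$. Hence $|f_J|^2\lesssim W_J*|f_J|^2$, and we are done. Otherwise $\ka\si^2\sim\Delta$, and a linear change of variables reduces us to
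$$
\la=\ka=1,\quad J=[0,1],\quad g(0)=g'(0)=0,\quad\si=:\de,\quad\Delta\sim\de^2 .
$$

{\bf Step 1.} Let $S_\tau:=\sum_{\theta\subset\tau}|f_\theta|^2$. We show that
\begin{equation}\label{kakeya}
\|S_J\|_2^2\lesssim\log(2/\de)\sum_\tau\|W_\tau*S_\tau\|_2^2 .
\end{equation}
For any $\xi\in\RR^3$ and $s\in J$, write $\xi=\xi_3\mathbf c(s)+(\xi_2-s\xi_3)\mathbf c'(s)+H_\xi(s)e_1$. Then $H_\xi'(s)=(\xi_2-s\xi_3)g''(s)$. So $H_\xi$ is either constant, or strictly monotone on each of at most two intervals covering $J$. It also follows that the norm dual to $\|\cdot\|_\tau$ is equivalent to $|\xi|_\tau:=\de^{-2}\sup_\tau|H_\xi|$.

Choose $A$ so that $|\xi|_\theta\le A$ on the Fourier support of $|f_\theta|^2$. Choose bump functions $\varphi_\tau$ which equal $1$ where $|\xi|_\tau\le2A$ and satisfy $|\check\varphi_\tau|\lesssim W_\tau$. Let $\tau^+$ be the parent of $\tau$, and put $\varphi_{J^+}:=0$. By telescoping,
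$$
\widehat{S_J}=\sum_\tau(\varphi_\tau-\varphi_{\tau^+})\widehat{S_\tau}.
$$
Suppose that the term with index $\tau\ne J$ does not vanish at $\xi$. Then $|H_\xi|\le A\de^2$ somewhere in $\tau$, and $|H_\xi|>2A\de^2$ somewhere in $\tau^+$. So $\tau^+$ contains one of the at most four points where $|H_\xi|=2A\de^2$. Thus only $O(\log(2/\de))$ terms are non-zero at $\xi$, and Plancherel's theorem gives \eqref{kakeya}.

{\bf Step 2.} For dyadic $r\in[\de,1]$ and dyadic intervals $I$, put
$$
f_I:=\sum_{\theta\subset I}f_\theta,\qquad S_\tau^r:=\sum_{I\subset\tau,\,|I|=r}|f_I|^2 .
$$
Let $r'$ be the least dyadic number with $r'\ge\max\{\de,r^{6/5}\}$. We claim that, for every $\ve'>0$,
\begin{equation}\label{iter}
\|S_J^r\|_2^2\le C_{\ve'}\de^{-\ve'}\|S_J^{r'}\|_2^2 .
\end{equation}
Apply \eqref{kakeya} with $r$ in place of $\de$, and with the corresponding $U_\tau$ and $W_\tau$. The sum of $\|S_\tau^{r'}\|_2^2$ over all $\tau$ of a given length is at most $\|S_J^{r'}\|_2^2$. It therefore suffices to bound $\|W_\tau*S^r_\tau\|_2$ by $\|S_\tau^{r'}\|_2$, up to an arbitrarily small power of $1/\de$.

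If $|\tau|\le r^{4/5}$, then on $2\tau\cap J$ the function $g$ differs from a quadratic polynomial by $O((r')^2)$. The cone generated by this parabola is a linear image of a piece of the light cone. The bound follows from Young's inequality, Khintchine's inequality, and \eqref{gwz} with $R\sim(r')^{-2}$.

If $|\tau|>r^{4/5}$, let $\zeta$ be an $L^2$-normalized Schwartz function adapted to $U_\tau$, with Fourier support in a small multiple of the polar body of $U_\tau$. Multiplication by $\zeta(x-\cdot)$ enlarges the range of $\xi_2/\xi_3$ on the Fourier support of $f_I$, $I\subset\tau$, by $O(r^2/|\tau|)=O(r')$. By orthogonality, $|\zeta|^2*S_\tau^r\lesssim|\zeta|^2*S_\tau^{r'}$. Since $W_\tau*|\zeta|^2\sim W_\tau$, the bound follows in this case too. This proves \eqref{iter}.

Finally, start from $r\sim\de^{\ve/4}$, where the Cauchy--Schwarz inequality gives $\|f_J\|_4^4\le r^{-2}\|S_J^r\|_2^2$. After $O_\ve(1)$ applications of \eqref{iter} we reach $r=\de$, and we conclude by \eqref{kakeya}.
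\end{proof}

\begin{prop}\label{cone}
Let $m=\sum_\theta m_\theta$, where $m_\theta$ is supported in $\Gamma_\theta$ and $|m_\theta|\le1$. Let $X\ge1$, and assume that for each $\tau$ there is a union $Y_\tau$ of at most $X$ translates of $U_\tau$ such that
$$
\sum_{\theta\subset\tau}\int_{\RR^3\setminus Y_\tau}|\check m_\theta|\le1 .
$$
Then $\|m\|_{M_p}\le C_{p,\ve}(|J|/\si)^\ve X^{\frac1p-\frac12}$ for $4/3<p<2$.
\end{prop}

\begin{proof}
Let $f$ be the characteristic function of a set $E$ of finite measure. Put $f_\theta:=m_\theta(D)f$ and $S_\tau:=\sum_{\theta\subset\tau}|f_\theta|^2$. Given a translate $U$ of $U_\tau$, split $f=f'+f''$, where $f'$ is the restriction of $f$ to $U-Y_\tau$. On $U$ we have $\sum_{\theta\subset\tau}|m_\theta(D)f''|^2\le1$. By Plancherel's theorem,
$$
\sum_\theta\|m_\theta(D)f'\|_2^2\lesssim|U-Y_\tau|\lesssim X|U|.
$$
Hence $\int_US_\tau\lesssim X|U|$ for every $U$, and so $\|W_\tau*S_\tau\|_\infty\lesssim X$. Moreover, the sum of $\|S_\tau\|_1$ over all $\tau$ of a given length is $O(|E|)$. Lemma \ref{envelope} now yields
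$$
\|m(D)f\|_4^4\le C_\ve(|J|/\si)^\ve X|E|.
$$
Marcinkiewicz interpolation with the $L^2$-bound, followed by duality, gives the result.
\end{proof}

\subsection{A lemma on semialgebraic functions}
We use some standard facts on semialgebraic sets of bounded complexity \cite{vdD}. A semialgebraic function of one variable is smooth off a set of bounded cardinality, and satisfies a non-trivial polynomial equation of bounded degree. Its derivatives again have bounded complexity. So do the real and imaginary parts of the lexicographically ordered roots, with respect to one variable, of a polynomial of bounded degree in two variables.

\begin{lemma}\label{whitney}
Let $f$ be a semialgebraic function of bounded complexity on an interval $I$. There is a set $Z\subset\RR$ of bounded cardinality such that, for every interval $J\subset I$ with $\dist(J,Z)\ge2|J|$, the function $f$ is analytic on $J$ and
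\begin{equation}\label{regular}
\sup_J|f^{(k)}|\le C_k|J|^{-k}\inf_J|f|,\qquad k\ge0 .
\end{equation}
The constants depend only on $k$ and the complexity.
\end{lemma}

\begin{proof}
Let $\sum_ja_j(s)f(s)^j=0$ be a square-free equation for $f$. Let $Z$ consist of the points where $f$ is not smooth, and of the real parts of the zeros of the discriminant and of the non-zero $a_j$. Then $f|_J$ extends holomorphically to the disc of radius $|J|$ concentric with $J$. On this disc each non-zero $|a_j|$ is comparable to a constant.

Where $f\neq0$, the two largest terms of the equation are comparable in modulus. So $|f|$ is comparable there to one of a bounded number of positive constants. Since the disc is connected, either $f\equiv0$ or $|f|$ is comparable to a single constant. Cauchy's estimates give \eqref{regular}.
\end{proof}

\section{Estimation of the maximal operator $\M$ when exactly one principal curvature vanishes}\label{proofmain}

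Let $\phi$ be given by \eqref{normal}, so that $1/p_0=1/2+1/(2N)$. For $\chi\in C_0^\infty(\RR^3\setminus\{0\})$ and $\la\ge2$, define $\mu^\la$ by $\widehat{\mu^\la}(\xi):=\chi(\xi/\la)\hat\mu(\xi)$. We shall prove the following estimate for a single dilation.

\begin{prop}\label{fixed}
There is a neighborhood $U$ of $x^0$ such that for every $\rho\in C_0^\infty(U)$, not necessarily positive, and every $\ve>0$,
$$
\|\widehat{\mu^\la}\|_{M_{p_0}}\le C_\ve\la^{-\frac1{p_0}+\ve}.
$$
\end{prop}

\subsection{Deduction of Theorem \ref{main} and Corollary \ref{cor}}
By Proposition \ref{nec} and \eqref{easy}, only the upper bounds for $p_c$ need proof. By \cite{Gr,BDIM,IKM}, only the case \eqref{normal} remains. We may assume $p_0<p<2$.

Stationary phase in $x_2$ and van der Corput's lemma in $x_1$ give $|\hat\mu(\xi)|\lesssim|\xi|^{-1/2-1/n}$. Interpolating with Proposition \ref{fixed}, we obtain $\|\widehat{\mu^\la}\|_{M_p}\lesssim\la^{-1/p-c}$ for some $c>0$. The function $\la^{-1}\xi\cdot\nabla\widehat{\mu^\la}$ is a bounded combination of multipliers of the same type. By the Sobolev embedding in $t$ (cf.\ \cite[Ch.~XI.3]{St93}), the operators
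$$
\M_j^\la f:=\sup_{2^j\le t\le2^{j+1}}|f*\mu^\la_t|
$$
have norm $O(\la^{-c})$ on $L^p$.

To combine the scales $j$ we use the bootstrap argument of Nagel, Stein and Wainger \cite{NSW}. Take $\chi$ from a dyadic partition of unity. The low frequency part of $\mu$ is controlled by the Hardy--Littlewood operator $M_{HL}$. Let $C(K)$ be the $L^p$-norm of $f\mapsto\sup_{2^{-K}\le t\le2^{K+1}}|A_tf|$, which is finite by the above.

Since $\mu\ge0$, we have $|f*\mu^\la_t|\lesssim A_t(M_{HL}f)$. Thus the map $(f_j)_{|j|\le K}\mapsto(\M_j^\la f_j)_{|j|\le K}$ has norm $O(C(K))$ on $L^p(\ell^\infty)$, and norm $O(\la^{-c})$ on $L^p(\ell^p)$. By interpolation, its norm on $L^p(\ell^2)$ is $O(\la^{-cp/2}C(K)^{1-p/2})$. Apply this to the Littlewood--Paley pieces of $f$ at frequencies $\sim2^{-j}\la$, and sum over dyadic $\la$. This gives $C(K)\lesssim1+C(K)^{1-p/2}$. So $C(K)$ is bounded in $K$, and $\M$ is bounded on $L^p$. \qed

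\subsection{Decomposition with respect to the distance to the roots}\label{decomp}
We turn to the proof of Proposition \ref{fixed}. Fix a small $\ve>0$ and let $\la$ be large. Implicit constants may depend on $\ve$.

Outside a narrow cone about the $\xi_3$-axis, $\widehat{\mu^\la}$ and its derivatives are negligible. By symmetry it suffices to treat $\xi_3>0$. Put $s:=\xi_2/\xi_3$. By stationary phase in $x_2$, the remaining part of $\widehat{\mu^\la}$ can be written as $\la^{-1/2}e^{-i\xi_3}\chi(\xi/\la)\,m(\xi)$, where
\begin{equation}\label{m}
m(\xi)=\int e^{-i(\xi_1u+\xi_3F(u,s))}a(u,s,\xi_3/\la)\,du .
\end{equation}
The amplitude $a$ is smooth, uniformly in $\la$, and is supported in a fixed compact subset of $V\times V\times(0,\infty)$. It suffices to write $m=m'+m''$ with
\begin{equation}\label{goal}
\|m'\|_{M_{p_0}}\lessapprox\la^{-\frac1{2N}},\qquad\int_{|\xi|\lesssim\la}|m''|\,d\xi\lesssim\la^{-5}.
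\end{equation}
Indeed, $\mu^\la$ has negligible $L^1$-norm outside a fixed ball, so we may multiply it by a fixed bump function. This operation on kernels is bounded on $M_{p_0}$, and afterwards the contribution of $m''$ has $L^1$-norm $O(\la^{-5})$.

By a partition of unity with $O(\la^{2\ve})$ terms, we localize $(u,s)$ to a square $Q=I_1\times I_2$ of side $\la^{-\ve}$ and center $(u_Q,s_Q)$. Let $P$ be the Taylor polynomial of $F$ at this center, of degree $\lceil20n/\ve\rceil$. Its coefficients are bounded, and on any fixed dilate of $Q$,
\begin{equation}\label{approx}
|\nabla^k(F-P)|\le C_k\la^{-20n+k\ve},\qquad k\ge0 .
\end{equation}
We absorb $e^{-i\xi_3(F-P)}$ into the amplitude, and so replace $F$ by $P$ in \eqref{m}.

Let $z_j(s)=u_j(s)+iy_j(s)$ be the complex roots of $P_{uu}(\cdot,s)$. On $Q$ we have
\begin{equation}\label{lower}
1\lesssim|\pa_u^nP|\lesssim|P_{uu}|\,\big(\min_j|u-z_j(s)|\big)^{2-n}.
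\end{equation}
In particular, the nearest root is at distance $O(1)$. We apply Lemma \ref{whitney} on $I_2$ to each of the functions
\begin{equation}\label{list}
u_j-u_Q,\quad u_j',\quad u_j-u_l,\quad y_j,\quad(\pa_u^kP)(u_j(s),s)\ \ (k\ge2),\quad\frac{d^2}{ds^2}P_u(u_j(s),s).
\end{equation}
Let $Z$ be the union of the resulting sets, together with the endpoints of $I_2$ and the points where the degree of $P_{uu}(\cdot,s)$ drops. Take a Whitney partition of unity $\{\chi_J\}$ on $I_2\setminus Z$, with $\chi_J$ supported in $J$ and $2|J|\le\dist(J,Z)\lesssim|J|$. Let $\sum_r\chi_1(\cdot/r)=1$ be a dyadic partition of unity on $(0,\infty)$. We decompose the amplitude by means of the cut-off functions
\begin{equation}\label{cut}
\chi_J(s)\prod_j\chi_1\big(|u-z_j(s)|/r_j\big).
\end{equation}
The terms with $|J|<\la^{-10}$ or $\min_jr_j<\la^{-10}$ are supported in a set of $(u,s)$ of area $O(\la^{-10})$. We collect them in $m''$, which then satisfies \eqref{goal}. There remain $O(\log\la)$ intervals $J$. On each of them $|z_j-u_Q|$ is comparable to a constant, so each $r_j$ takes $O(\log\la)$ values. It therefore suffices to prove the first estimate in \eqref{goal} for a single non-zero term.

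Fix such a term, and denote it again by $m$ and its amplitude by $a$. Number the roots so that $r:=r_1$ is the smallest of the $r_j$. Then $\la^{-10}\le r\lesssim1$, and $a$ is supported in the strip
$$
\Sigma:=\{(u,s):\ s\in J,\ |u-u_1(s)|\le Cr\}.
$$
We allow $C$ to increase by bounded factors below. At some point of $J$ we have $|u_1-u_Q|\lesssim r+\la^{-\ve}$ and $|u_j-u_1|+|y_j|\lesssim r_j$. By \eqref{regular}, these bounds hold on all of $J$. So $\Sigma$ is bounded, and it lies in a fixed dilate of $Q$ if $r\le\la^{-\ve}$. Define $w$ by
$$
\frac1w:=\frac1{|J|}+\frac{\sup_J|u_1'|}r .
$$
By \eqref{regular}, $|u_1^{(k)}|\lesssim rw^{-k}$ and hence $|z_j^{(k)}|\lesssim r_jw^{-k}$ for $k\ge1$. Consequently
\begin{equation}\label{amp}
|\pa_u^i\pa_s^k\pa_t^la(u,s,t)|\lesssim(\la^\ve/r)^i(\la^\ve/w)^k .
\end{equation}
Finally, write
\begin{equation}\label{expand}
P_u(u_1(s)+rv,s)=g(s)+\sum_{k\ge1}c_k(s)v^k ,
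\end{equation}
and put
$$
\be:=\max_k\sup_J|c_k|,\qquad\ka:=\sup_J|g''|,\qquad\si_0:=\min\{|J|,(\be/\ka)^{1/2}\}.
$$
The functions $c_k$ and $g''$ satisfy \eqref{regular}. In particular \eqref{curv} holds, and
\begin{equation}\label{strip}
|P_u-g|\lesssim\be,\qquad|P_{us}-g'|\lesssim\be/w\qquad\text{on }\Sigma .
\end{equation}

\subsection{Relations between the parameters}

\begin{lemma}\label{param}
\begin{itemize}
\item[(a)] $|P_{uu}|\sim\be/r$ on the support of $a$, and $r^{n-1}\lesssim\be\lesssim1$.
\item[(b)] $w^{-2}\lesssim\be^{-1}+\si_0^{-2}$.
\item[(c)] $\si_0\lessapprox\be\,r^{1-N}$.
\item[(d)] $|J|/w\lessapprox\be\,r^{1-2N}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) At a point $(u,s)$ of the support, all roots are at distance $\gtrsim r$ from $u$. So $|P_{uu}(u,s)|$ is comparable to the supremum of $|P_{uu}(\cdot,s)|$ over the section of $\Sigma$, which is $\sim\be/r$. The lower bound for $\be$ now follows from \eqref{lower}. The upper bound holds because $\Sigma$ is bounded.

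(b) The polynomial $\sum_kkc_kv^{k-1}$ has the root $v=iy_1/r=O(1)$. Hence $\max_{k\ge2}|c_k|\sim\be$. Differentiating \eqref{expand} twice in $s$, with $u$ fixed, gives for $|v|\le1$
$$
P_{uss}=g''+\Big(\frac{u_1'}r\Big)^2\sum_kk(k-1)c_kv^{k-2}+O\Big(\frac\be{w|J|}\Big).
$$
The left side is bounded, and we can choose $v$ so that the sum has size $\be$. Thus $\be w^{-2}\lesssim1+\ka+\be/(w|J|)$. This implies $w^{-2}\lesssim\be^{-1}+\ka/\be+|J|^{-2}$, which is (b).

For the rest, note that $|J|/w\sim1+r^{-1}\osc_Ju_1$, since $u_1'$ satisfies \eqref{regular}. If $r\ge\la^{-\ve}$, then (c) and (d) follow from (a). So let $r<\la^{-\ve}$. Then $\Sigma\subset V\times V$, and \eqref{approx} holds on $\Sigma$.

(c) On a subinterval of $J$ of length $\si_0$, the function $g$ differs from an affine function $\ell$ by $O(\be)$. By \eqref{strip}, \eqref{approx} and (a), we have $|F_u-\ell|\lesssim\be$ on the corresponding part of $\Sigma$. Proposition \ref{sublevel} gives $\si_0r^{N-1}\lesssim\be$.

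(d) The bound for $c_{n-2}$ and \eqref{approx} give $|\pa_u^{n-1}F(u_1(s),s)|\lesssim\be r^{2-n}$. Hence $|u_1-\al|\lesssim\be r^{2-n}$ on $J$, and
$$
\osc_Ju_1\lesssim\be r^{2-n}+|J|.
$$
If the first term dominates, then $|J|/w\lesssim\be r^{1-n}$ by (a), and (d) follows because $n\le2N$. Otherwise $|u_1'|\lesssim1$. Then $g'=P_{us}+P_{uu}u_1'$ is bounded, so $\ka|J|\lesssim1$. By the definition of $\si_0$ and by (c),
$$
|J|\lesssim\si_0+\si_0^2/\be\lessapprox\be r^{2-2N}.
$$
Since now $|J|/w\lesssim1+|J|/r$, this again gives (d).
\end{proof}

\subsection{Localization of the multipliers and of their kernels}
Put
$$
L:=\la^{2\ve}\max\{1,\la r\be\},\qquad\Delta:=\frac L{\la r}\ge\la^{2\ve}\be ,
$$
and use the notation of Subsection \ref{cones} for these $J,g,\la,\Delta$. Since $g$ is bounded, $\ka\lesssim|J|^{-2}$. So $r,\be,w,\Delta,\si$ all lie between two fixed powers of $\la$.

Split $m=\sum_\theta m_\theta$ by a smooth partition of unity in $s$ subordinate to the intervals $2\theta$, and let $a_\theta$ be the amplitude of $m_\theta$. The trivial estimate, together with van der Corput's lemma and Lemma \ref{param}(a), gives
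\begin{equation}\label{sup}
|m_\theta|\lessapprox rL^{-1/2}.
\end{equation}
Where $D:=|\xi_1/\xi_3+g(s)|\ge\Delta/2$, the $u$-derivative of the phase has size $\la D$, by \eqref{strip}. By \eqref{amp} and \eqref{expand}, each integration by parts in $u$ gains a factor $\la^\ve/(r\la D)\lesssim\la^{-\ve}$. We may therefore multiply $m_\theta$ by a smooth cut-off to the set $D\le\Delta$, and this changes its kernel by a function of negligible $L^1$-norm. The resulting multiplier is supported in $\Gamma_\theta$.

\begin{lemma}\label{cover}
For each $\tau$ there is a union $Y_\tau$ of at most $X$ translates of $U_\tau$ outside which every $\check m_\theta$, $\theta\subset\tau$, has negligible $L^1$-norm. Here
$$
X\lessapprox L\Big(\frac{|J|}w+\la\si^2+\frac{\si^2}{w^2}\Big).
$$
\end{lemma}

\begin{proof}
We may work without the cut-off just introduced. Fourier inversion in $\xi_1$ gives
$$
\check m_\theta(x)=c\la^2\iint e^{i\la t(x_2s+x_3-P(x_1,s))}a_\theta(x_1,s,t)\,t\,ds\,dt .
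$$
Decompose the $s$-integral smoothly into intervals of length $\om:=\min\{w,\si,\la^{-1/2}\}$. Since $\la\om^2\le1$, on each of them we can linearize $P(x_1,\cdot)$ and absorb the error into the amplitude. The phase is then linear in $(ts,t)$, and we integrate by parts using \eqref{amp}. We find that, up to a function of negligible $L^1$-norm, $\check m_\theta$ is supported in the set of points
\begin{equation}\label{points}
x=\Phi(u,s)+y\,\mathbf e(s)+y'e_3,\qquad|y|\lessapprox\frac1{\la\om},\quad|y'|\lessapprox\frac1\la ,
\end{equation}
with $(u,s)\in\Sigma$ and $s\in2\theta$. Here $\Phi:=(u,P_s,P-sP_s)$ and $\mathbf e(s):=(0,1,-s)$.

Put $M:=\la\si^2$ and $\mathbf v(s):=(1,g',g-sg')$. The vector $\mathbf v(s)$ is orthogonal to $\mathbf c(s)$ and $\mathbf c'(s)$, and $\mathbf e(s)$ is orthogonal to $\mathbf c(s)$. Thus, for $s\in2\tau\cap J$,
\begin{equation}\label{sizes}
\|\mathbf v(s)\|_\tau\sim\la\Delta,\qquad\|\mathbf e(s)\|_\tau\sim\frac M{|\tau|},\qquad\|e_3\|_\tau\sim\frac M{|\tau|^2}.
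\end{equation}
By direct computation and \eqref{strip}, on $\Sigma$ we have
\begin{equation}\label{tangent}
\Phi_s=P_{ss}\,\mathbf e(s),\qquad\Phi_u=\mathbf v(s)+O(\be/w)\,\mathbf e(s)+O(\be)\,e_3 .
\end{equation}

Let $l:=\min\{w,|\tau|,|\tau|M^{-1/2}\}$, so that $\om\le l\le\om|\tau|/\si$. Since $l\le w$, the function $u_1$ varies by $O(r)$ on intervals of length $l$. So the part of $\Sigma$ over $2\tau$ is covered by $O(L|\tau|/l)$ rectangles with sides $r/L=1/(\la\Delta)$ in $u$ and $l$ in $s$.

Fix a point $(u_*,s_*)$ in one of these rectangles. We apply \eqref{tangent}, moving first in $u$ and then in $s$, and use $\mathbf e(s)=\mathbf e(s_*)+O(l)e_3$. The points \eqref{points} which belong to this rectangle then take the form
$$
x=\Phi(u_*,s_*)+t_1\mathbf v(s_*)+t_2\mathbf e(s_*)+t_3e_3,
$$
where
$$
|t_1|\lesssim\frac1{\la\Delta},\qquad|t_2|\lessapprox l+\frac1{\la\om},\qquad|t_3|\lessapprox\frac1\la+l^2+\frac l{\la\om}\lesssim\frac{|\tau|^2}M .
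$$
By \eqref{sizes}, they are covered by $\lessapprox1+(l+1/(\la\om))M/|\tau|$ translates of $U_\tau$. Summing over the rectangles, we obtain
$$
X\lessapprox L\Big(\frac{|\tau|}l+M+\frac{\si^2}{\om^2}\Big).
$$
Finally, $|\tau|/l\lesssim|J|/w+M$ and $\si^2/\om^2\le1+M+\si^2/w^2$, while $|J|/w\ge1$.
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{fixed}}
We have $\la\le L/(r\be)$. Since $\si^2\le\si_0^2\Delta/\be$, we also have $\la\si^2\le L\si_0^2/(r\be)$. Lemma \ref{param} and the inequality $n\le2N$ therefore give
\begin{align*}
\la\,\frac{|J|}w&\lessapprox Lr^{-2N},\\
\la\cdot\la\si^2&\le L^2\Big(\frac{\si_0}{r\be}\Big)^2\lessapprox L^2r^{-2N},\\
\la\,\frac{\si^2}{w^2}&\lesssim L\Big(\frac{\si_0^2}{r\be^2}+\frac1{r\be}\Big)\lessapprox Lr^{-2N}.
\end{align*}
Hence $X\lessapprox\la^{-1}L^3r^{-2N}$. By \eqref{sup}, Lemma \ref{cover} and Proposition \ref{cone},
$$
\|m\|_{M_{p_0}}\lessapprox rL^{-\frac12}X^{\frac1{2N}}\lessapprox\la^{-\frac1{2N}}L^{\frac3{2N}-\frac12}\le\la^{-\frac1{2N}},
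$$
because $N\ge3$. This proves \eqref{goal}, and with it Proposition \ref{fixed}, Theorem \ref{main} and Corollary \ref{cor}. \qed

\section{Failure of the geometric conjecture in dimensions $d\ge21$}\label{high}

Let $\cP$ be the $15$-dimensional space of real polynomials of degree at most $4$ in $v\in\RR^2$. We identify $\RR^{21}$ with $\cP\times\RR^6$, taking the constant term $P(0)$ as the last coordinate. If the non-constant coefficients of $P\in\cP$ are small, then
$$
\Lambda(P):=\min_{|v|\le1}\big(|v|^2+P(v)\big)
$$
is attained at a unique, non-degenerate minimum point near $0$. The function $\Lambda$ is analytic and concave, and $\Lambda(P+c)=\Lambda(P)+c$. Near $x^0:=(1,0)$ we define
$$
S:=\{(P,z)\in\cP\times\RR^6:\ \Lambda(P)=1+|z|^2\}.
$$
This is the graph of $1+\phi$, where $\phi=|z|^2-\Lambda(P-P(0))$. The function $\phi$ is convex and analytic, and equals $|z|^2+|\nabla P(0)|^2/4$ up to terms of third order. So $S$ has eight non-vanishing principal curvatures, and
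\begin{equation}\label{decay}
|\hat\mu(\xi)|\lesssim|\xi|^{-4}.
\end{equation}

\subsection{A lower bound for $p_c$}
We test $\M$ on a neighborhood of the curved set of fourth powers of affine functions. The use of all directions of these affine functions is suggested by the two-dimensional Tarry problem, for which see Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}.

Every $P\in\cP$ with a non-zero coefficient $c$ of $v_2^4$ can be written uniquely as
$$
P=c\,\ell^4+Q_2(v_1)\ell^2+Q_3(v_1)\ell+Q_4(v_1),\qquad\ell=v_2-a_0-a_1v_1,\quad\deg Q_j\le j .
$$
This parametrization is triangular, with Jacobian $16c^2$. Fix a small $c_0>0$ and a large $C_0$. For small $\de>0$, let $E$ be the set of all $(P,z)$ such that
$$
c_0\le c\le2c_0,\qquad|a_0|,|a_1|\le1,\qquad|z|\le\de^4,\qquad|Q_4(0)|\le C_0\de^4,
$$
and all other coefficients of $Q_j$ are at most $\de^j$ in modulus, for $j=2,3,4$. Then
$$
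|E|\sim\de^{2\cdot3+3\cdot4+4\cdot5+4\cdot6}=\de^{62}.
$$

Let $\rho(x^0)>0$. Let $y^*=(P^*,z^*)\in S$ be close to $x^0$, let $v^*$ be the minimum point of $|v|^2+P^*$, and let $1\le t\le2$. Consider $(P,z)\in E$ with $Q_4(0)=0$ and $|\ell(v^*)|\le\de$. Then $P(v^*)=O(\de^4)$ and $\nabla P(v^*)=O(\de^3)$. Since $|v|^2+P^*+P/t$ is uniformly convex on the unit disc, it follows that
$$
\Lambda(P^*+P/t)=\Lambda(P^*)+O(\de^4)=1+|z^*+z/t|^2+O(\de^4).
$$
After changing $Q_4(0)$ by $O(\de^4)$, we thus have $y^*+(P,z)/t\in S$, and still $(P,z)\in E$.

The condition $|\ell(v^*)|\le\de$ restricts $a_0$ to an interval of length $2\de$. Hence
$$
\M\chi_{-E}(ty^*)\ge\mu(y^*+E/t)\gtrsim\de\cdot\de^{62}/\de^4=\de^{59}.
$$
By transversality, the points $ty^*$ fill a set of positive measure which does not depend on $\de$. If $\M$ is $L^p$-bounded, then $\de^{59p}\lesssim\de^{62}$. Therefore $p_c(x^0)\ge62/59$.

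\subsection{A determinant inequality}
For $x\in\RR^2$, let $\ev_x\in\cP^*$ be evaluation at $x$. The bound for $|O|$ in the following proof is an instance of the Oberlin condition studied by Gressman \cite{Gre}.

\begin{lemma}\label{det}
Let $0<w<1/2$, and let $\B\subset\cP^*$ be a centered ellipsoid which contains the ball of radius $w$. Let $O:=\{|x|\le1:\ev_x\in\B\}$, and let $O^+$ be the $Cw^{1/2}$-neighborhood of $O$. Then
$$
|O^+|^{20}\lesssim(\log1/w)^{20}\,|\B|.
$$
\end{lemma}

\begin{proof}
Let $a$ be the larger of the measures of the two coordinate projections of $O$, say the first. The set $O$ is compact and semialgebraic of bounded complexity. Its boundary therefore consists of $O(1)$ points and monotone arcs, each of length at most $2a$. So
$$
|O^+|\lesssim w+w^{1/2}a+|O|.
$$
We estimate the three terms in turn, using that $|\B|$ dominates the determinant of any $15$ elements of $\B$. First, $|\B|\gtrsim w^{15}\ge w^{20}$.

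Next, take evaluation at five points of $O$ whose first coordinates are separated by $\gtrsim a$. Add $w$ times the ten coefficient functionals of the monomials which involve $v_2$. Vandermonde's formula gives $|\B|\gtrsim w^{10}a^{10}\gtrsim(w^{1/2}a)^{20}$.

Finally, we may assume $|O|\ge w$. By pigeonholing, there are $b_1,b_2$ with $b_1b_2\gtrsim|O|/\log(1/w)$ such that the vertical sections of $O$ have measure at least $b_2$ over a set of measure $b_1$. Choose $t_0,\dots,t_4$ in this set, separated by $\gtrsim b_1$. In the section over $t_i$ choose $5-i$ points, separated by $\gtrsim b_2$. The polynomials $v_2^j\prod_{k<i}(v_1-t_k)$, $i+j\le4$, arise from the monomials by a unipotent change of basis. In this basis, the matrix of the $15$ evaluations is block triangular. Its determinant is, in modulus, at least a constant times
$$
\prod_{i=0}^4b_1^{\,i(5-i)}\,b_2^{\binom{5-i}2}=(b_1b_2)^{20}.\qedhere
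$$
\end{proof}

\subsection{An upper bound for $\pg$}
In \eqref{geom} we may intersect $T$ with a fixed large ball. We shall prove that for such $T$, and $21/20<p<2$,
\begin{equation}\label{strong}
\int_{\RR^{20}}\sup_{y_{21}}|((y',y_{21})+T)\cap S|^p\,dy'\lesssim|T|.
\end{equation}
By John's theorem we may assume that $T$ is an ellipsoid. Its polar body $T^*$ contains a ball of radius $\sim1$. Choose $f\ge\chi_T$ with $\|f\|_\infty\lesssim1$, $\|f\|_1\lesssim|T|$ and $\hat f$ supported in $T^*$. Choose $\rho\ge0$ with small support and with $\rho\ge1$ over $\Omega$. Then $|(y+T)\cap S|\le f*\mu(y)$.

Decompose $\mu$ into dyadic frequency pieces $\mu^\la$ as in Section \ref{proofmain}. By Bernstein's inequality in the last variable, \eqref{strong} follows once we know that $\|f*\mu^\la\|_p^p\lesssim\la^{-1-c}|T|$ for some $c>0$. By \eqref{decay}, $\|f*\mu^\la\|_2^2\lesssim\la^{-8}|T|$. In view of H\"older's inequality, it thus suffices to prove
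\begin{equation}\label{crit}
\int|f*\mu^\la|^{21/20}\lessapprox\la^{-1}|T|.
\end{equation}

We parametrize $S$ by $(x,z,R)$, through
$$
P(v)=1+|z|^2+R(v-x)-|v|^2 .
$$
Here $x\in\RR^2$ is small, and $R\in\cP$ is close to $|v|^2$ and has no constant or linear terms. Split $\mu=\sum_\nu\mu_\nu$ by a smooth partition of unity in $x$ at scale $\la^{-1/2}$, with centers $x_\nu$. Write $\xi=(\xi',\xi'')\in\cP^*\times\RR^6$, and let $t:=\xi'(1)$ be the last coordinate of $\xi$. We claim that, for $|\xi|\sim\la$, the function $\hat\mu_\nu$ and its derivatives are negligible unless
\begin{equation}\label{support}
|t|\sim\la\quad\text{and}\quad|\xi'-t\,\ev_x|\lesssim\la^{2\ve}\quad\text{for some $x$ with }|x-x_\nu|\lesssim\la^{-\frac12+\ve}.
\end{equation}

Indeed, if $|t|\ll\la$, the gradient of the phase has size $\la$. The phase depends on $(x,R)$ only through $\xi'(R(\cdot-x))$, which is linear in $R$. So we can integrate by parts in $R$, unless there is a point $x_*$ in the support such that $|\xi'((\cdot-x_*)^\al)|\le\la^\ve$ for $2\le|\al|\le4$. In that case, for some $k\in\RR^2$,
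$$
\xi'=t\,\ev_{x_*}+k\cdot\nabla\ev_{x_*}+O(\la^\ve).
$$
The $x$-gradient of the phase is then $-D^2R(x_*-x)k+O(\la^{1/2})$, and its higher derivatives are $O(\la)$. If $|k|\ge\la^{1/2+\ve}$, we integrate by parts in $x$. Otherwise \eqref{support} holds with $x=x_*+k/t$, by Taylor's formula. This proves the claim.

Let $\K$ be the projection of $T^*$ to $\cP^*$. We apply Lemma \ref{det} with $w:=\la^{-1+2\ve}$ and $\B:=C_1w\K$, where $C_1$ is large. If $\xi$ lies within distance $1$ of $T^*$ and satisfies \eqref{support}, then $x\in O$. Hence $\|f*\mu_\nu^\la\|_1/|T|$ is negligible unless $\dist(x_\nu,O)\lesssim w^{1/2}$. If $O$ is empty, this already gives \eqref{crit}. Otherwise $|O^+|\gtrsim\la^{-1}$, and the remaining $\mu_\nu$ have total mass $\lesssim|O^+|$. So
\begin{equation}\label{L1}
\|f*\mu^\la\|_1\lesssim|T|\,|O^+|.
\end{equation}

The set $O$ is covered by $\lesssim\la^2|O^+|$ discs of radius $1/\la$. Thus the $\xi'$ which satisfy \eqref{support} for some $\nu$ and some $x\in O$ form a set of measure $\lessapprox\la^3|O^+|$. Each fibre of $T^*$ over $\K$ has measure $\lesssim|T^*|/|\K|\lessapprox(|T|\la^{15}|\B|)^{-1}$. By Plancherel's theorem, \eqref{decay} and Lemma \ref{det}, for every $K$,
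\begin{equation}\label{L2}
\|f*\mu^\la\|_2^2\lessapprox|T|^2\la^{-8}\,\frac{\la^3|O^+|}{|T|\la^{15}|\B|}+\la^{-K}|T|\lessapprox|T|\,\la^{-20}|O^+|^{-19},
\end{equation}
where the last step uses $K\ge20$. Since $\int|G|^{21/20}\le(\int|G|)^{19/20}(\int|G|^2)^{1/20}$, the estimates \eqref{L1} and \eqref{L2} give \eqref{crit}. This proves Theorem \ref{counter} for $d=21$.

\subsection{The case $d>21$}
We use the cylinder $S\times\RR^{d-21}$. The product of $E$ with a ball shows that still $p_c(x^0)\ge62/59$.

Let $T\subset\RR^d$ be a symmetric convex body inside a fixed ball, with slices $T_\eta\subset\RR^{21}$, $\eta\in\RR^{d-21}$. Each slice lies in a translate of the symmetric convex set $T_\eta-T_\eta$, which has comparable volume. By \eqref{strong} and the inequalities of Minkowski and H\"older, the $p$-th root of the left side of \eqref{geom} is at most
$$
C\int|T_\eta|^{1/p}\,d\eta\lesssim|T|^{1/p},\qquad21/20<p<2 .
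$$
Thus $\pg(x^0)\le21/20$, and the proof of Theorem \ref{counter} is complete. \qed

\end{document}
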